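\documentclass[10pt]{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\GamL}{\Gamma\mathrm{L}}
\newcommand{\RF}{\mathrm{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

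\begin{document}

\title{\textbf{Characterizing linear groups \\ by residual finiteness growth}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a finitely generated group with no non-trivial finite or abelian normal subgroup has polynomial residual finiteness growth if and only if it is linear over a finite product of fields. In particular, polynomial residual finiteness growth characterizes linearity for hyperbolic groups, with no restriction on the finite quotients. We construct examples showing that neither hypothesis on normal subgroups can be dropped.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $X$ and word norm $\norm{\cdot}$. For $\gamma\neq 1$, let $\mathrm{D}_\Gamma(\gamma)$ be the least order of a finite group $Q$ for which some homomorphism $\Gamma\to Q$ does not kill $\gamma$, with value $\infty$ if there is no such group. The \textbf{residual finiteness growth} of $\Gamma$, introduced by Bou-Rabee \cite{B10}, is
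\[ \RF_\Gamma(m)=\max\set{\mathrm{D}_\Gamma(\gamma) : \gamma\neq 1,\ \norm{\gamma}\leq m}. \]
Allowing only the groups $\GL(n,\F_q)$ as targets $Q$ gives a function $\RF_{\Gamma,\mathrm{L}}$, and allowing only finite simple groups gives a function $\RF_{\Gamma,\mathrm{S}}$. Both are at least $\RF_\Gamma$. We write $f(m)\preceq m^D$ if $f(m)\leq Cm^D$ for some $C$ and all $m\geq1$, and we call $f$ \textbf{polynomially bounded} if this holds for some $D\in\N$. For our three functions these conditions do not depend on $X$.

Bou-Rabee and McReynolds proved that $\RF_\Gamma$ is polynomially bounded for finitely generated linear groups \cite{BM15}. In \cite{BM16} they obtained a converse for the two restricted functions: a hyperbolic group is linear if $\RF_{\Gamma,\mathrm{L}}$ or $\RF_{\Gamma,\mathrm{S}}$ is polynomially bounded. Their proof also covers uniformly malabelian groups that contain an element of infinite order. Here a non-trivial group is \textbf{malabelian} if no two non-trivial normal subgroups, equal or not, commute with each other. Uniformity asks that this be witnessed by conjugating elements of bounded length. Our main result gives the converse for $\RF_\Gamma$ itself, and for a much larger class of groups.

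\begin{theorem}\label{T:Main}
Let $\Gamma$ be a finitely generated group with no non-trivial finite normal subgroup and no non-trivial abelian normal subgroup. The following are equivalent:
\begin{itemize}
\item[(a)] $\RF_\Gamma$ is polynomially bounded.
\item[(b)] $\RF_{\Gamma,\mathrm{S}}$ is polynomially bounded.
\item[(c)] $\RF_{\Gamma,\mathrm{L}}$ is polynomially bounded.
\item[(d)] $\Gamma$ embeds in $\GL(n,\K_1)\times\dots\times\GL(n,\K_s)$ for some $n,s\in\N$ and fields $\K_i$.
\end{itemize}
The same equivalence holds, with $s=1$, for every finitely generated group that is hyperbolic, acylindrically hyperbolic, or malabelian.
\end{theorem}

More than one field can be needed, as for $\SL(3,\F_2[t])\times\SL(3,\F_5[t])$. By Theorem \ref{T:Main}, $\RF_\Gamma$ is not polynomially bounded for the residually finite non-linear hyperbolic groups of Tholozan--Tsouvalas \cite{TT22}. The same is true of $\Aut(F_n)$ for $n\geq3$, which is malabelian and is non-linear by \cite{FP92}. The mapping class group of a closed surface of genus at least $3$ is acylindrically hyperbolic, so it is linear if and only if its residual finiteness growth is polynomially bounded.

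We deduce Theorem \ref{T:Main} from a statement about all finitely generated groups. Let $R(\Gamma)$ be the union of the virtually solvable normal subgroups of $\Gamma$. This is a normal subgroup, and it is trivial exactly when $\Gamma$ has no non-trivial finite or abelian normal subgroup.

\begin{theorem}\label{T:Structure}
For each $D\in\N$ there exists $n\in\N$ with the following property. If $\Gamma$ is finitely generated and $\RF_\Gamma(m)\preceq m^D$, then $\Gamma/R(\Gamma)$ embeds in $\GL(n,\K_1)\times\dots\times\GL(n,\K_s)$ for some fields $\K_1,\dots,\K_s$. Moreover, $\Gamma$ is virtually solvable or contains a non-abelian free subgroup.
\end{theorem}

One might hope that every group with $\RF_\Gamma$ polynomially bounded is linear over a commutative ring, at least modulo a virtually solvable normal subgroup. This is false, and both hypotheses on normal subgroups in Theorem \ref{T:Main} are necessary.

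\begin{theorem}\label{T:Examples}
There are finitely generated groups $\Gamma_1,\Gamma_2$ that satisfy (a), (b) and (c) of Theorem \ref{T:Main}, are not linear over any commutative ring, and have the following properties.
\begin{itemize}
\item[(i)] $\Gamma_1$ has no non-trivial abelian normal subgroup. No quotient of $\Gamma_1$ by a virtually solvable normal subgroup is linear over a commutative ring.
\item[(ii)] $\Gamma_2$ is torsion-free.
\end{itemize}
\end{theorem}

We do not know whether a finitely presented group can have polynomially bounded $\RF_\Gamma$ without being linear over a commutative ring.

Lubotzky \cite{Lub88} characterized finitely generated linear groups in characteristic zero by means of $p$--congruence structures. The closest work to ours after \cite{BM16} is that of Koberda and Pengitore \cite{KP25}, on groups between $\Inn(G)$ and $\Aut(G)$ for $G$ uniformly malabelian. They deduce linearity from a polynomial bound for invariant quotients that are products of simple groups of Lie type, over fields of bounded degree over the prime field. The groups they consider are malabelian, so Theorem \ref{T:Main} applies to them, with no condition on the quotients or on the fields.

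From \cite{BM11,BM16} we take the idea of using common multiples to force an element of large order into a small finite quotient, and then bounding the rank. Disposing of solvable groups through their derived length, reducing to subgroups of $\Aut(T)\wr\Sym(k)$, and appealing to diameter bounds are familiar steps in the construction of short laws for finite groups \cite{KT16,Tho17}. There are two further ingredients. First, a polynomial bound on $\RF_\Gamma$ itself supplies short common multiples, so no uniformity need be assumed (Proposition \ref{P:CM}). Second, field automorphisms can be controlled by making several well-chosen elements have large order at once (Proposition \ref{P:Rank}). We use the classification of finite simple groups. To avoid assuming an element of infinite order, we also use Zelmanov's solution of the restricted Burnside problem \cite{Zel} and a theorem of Breuillard--Tointon \cite{BT16}.

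\section{Finite Groups}

This section collects the facts about finite groups that we need. Logarithms are to base $2$. We write $g^h=h^{-1}gh$, $\ncl{g}$ for the normal closure of $g$, and $G^{(d)}$ for the $d$th derived subgroup of $G$. As in \cite{BM16}, $m_1(Q)$ is the largest order of an element of $Q$. An element or subgroup \textbf{survives} in a quotient if its image there is non-trivial.

A finite group $Q$ is malabelian if and only if it has a unique minimal normal subgroup and this subgroup, the socle, is non-abelian. In that case the socle is $T^k$ with $T$ simple, its centralizer is trivial, and $Q\leq\Aut(T)\wr\Sym(k)$.

\begin{lemma}\label{L:Basic}
Let $Q$ be a finite group with a symmetric generating set $X$.
\begin{itemize}
\item[(a)] The normal closure of $S\subset Q$ is generated by the elements $s^\mu$ with $s\in S$ and $\norm{\mu}\leq\log\abs{Q}$.
\item[(b)] There is an absolute constant $c_0$ such that if $W\lhd Q$ and $W^{(d)}\neq1$ for some $d\geq c_0\log\log(4\abs{Q})$, then $W$ survives in a malabelian quotient of $Q$.
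\end{itemize}
\end{lemma}

\begin{proof}
(a) The subgroups $H_j=\langle s^\mu : s\in S,\ \norm{\mu}\leq j\rangle$ increase with $j$, and a proper inclusion at least doubles the order. So $H_j=H_{j+1}$ for some $j\leq\log\abs{Q}$, and this subgroup is normalized by $X$.

(b) A finite solvable group of composition length $c\geq1$ has derived length $O(1+\log c)$ by Glasby \cite{Gla89}. For a suitable $c_0$, therefore, $W$ is not solvable, and it survives in the quotient $\bar Q$ of $Q$ by its solvable radical. The minimal normal subgroups of $\bar Q$ are non-abelian and their product has trivial centralizer. So $W$ acts non-trivially on one of them, say $A$, and $\bar Q/C_{\bar Q}(A)$ is the required quotient.
\end{proof}

\begin{lemma}\label{L:Diam}
For each $\epsilon>0$ there exists $\delta>0$ such that if a finite group $Q$ has diameter at least $\abs{Q}^\epsilon$ with respect to some symmetric generating set, then $m_1(Q)\geq\abs{Q}^\delta$.
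\end{lemma}

\begin{proof}
Let $\Delta$ be the diameter. By \cite[Thm 1.3]{BT16}, there are $c=c(\epsilon)$ and $H\lhd Q$ such that $H$ lies in the ball of radius $c\Delta^{3/4}$, and $Q/H$ has an abelian subgroup of rank and index at most $c$. If $\abs{Q}$ is large in terms of $\epsilon$, then $Q/H$ has diameter, and hence order, at least $\Delta/2$. Thus $m_1(Q)\geq m_1(Q/H)\geq(\Delta/2c)^{1/c}$. The finitely many remaining groups are handled by decreasing $\delta$.
\end{proof}

\subsection{Semilinear representations}

For a finite field $\F$, let $\GamL(n,\F)=\GL(n,\F)\rtimes\Aut(\F)$.

\begin{lemma}\label{L:Semilinear}
For each $\delta>0$ there exists $n=n(\delta)$ with the following property. If $Q$ is a finite malabelian group and $m_1(Q)\geq\abs{Q}^\delta$, then there are a normal subgroup $Q_1$ of index at most $n$, a field $\F$ with $\abs{\F}\leq\abs{Q}$, and homomorphisms $\psi_1,\dots,\psi_n\colon Q_1\to\GamL(n,\F)$ that have the same image and satisfy $\bigcap_i\ker\psi_i=1$.
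\end{lemma}

\begin{proof}
For groups of bounded order we can take $Q_1=1$, so we assume $\abs{Q}$ is large in terms of $\delta$. Let $T_1\times\dots\times T_k\cong T^k$ be the socle. We use the standard estimates $\abs{\Aut(T)}\leq\abs{T}^2$ and $\abs{\Out(T)}=O(\log\abs{T})$, and Landau's estimate $\log m_1(\Sym(k))=O(\sqrt{k\log k})$. The exponent of $\Aut(T)^k$ divides $\abs{\Aut(T)}$, so
\[ \abs{T}^{\delta k}\leq m_1(Q)\leq\abs{T}^2\,m_1(\Sym(k)). \]
As $\abs{T}\geq60$, this bounds $k$ in terms of $\delta$. Hence $\abs{T}$ is large. From
\[ \abs{T}^{\delta k}\leq m_1(Q)\leq k!\,\big(\abs{\Out(T)}\,m_1(T)\big)^k \]
we now get $m_1(T)\geq\abs{T}^{\delta/2}$. As in \cite[Lem 2.2]{BM16}, it follows that $T$ is of Lie type, with rank bounded in terms of $\delta$. Indeed, large alternating groups are excluded by Landau's estimate. A classical group with natural module $\F_q^d$ has $m_1(T)\leq q^d$ and $\abs{T}\geq q^{cd^2}$ for an absolute constant $c>0$.

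By Steinberg's description of automorphisms \cite[Thm 2.5.1]{GLS98}, the inner, diagonal and field automorphisms of $T$ generate a subgroup $\mathrm{Inndiag}(T)\rtimes\Aut(\F)$ of index at most $6$ in $\Aut(T)$. Here $\F$ is the field of the Chevalley group from which $T$ is obtained, possibly by twisting, and $\abs{\F}\leq\abs{T}$. The action on the Chevalley Lie algebra over $\F$ embeds this subgroup in $\GamL(n_0,\F)$, with $n_0$ bounded in terms of the rank.

Consequently there is a subgroup $Q_0\leq N_Q(T_1)$ of index at most $6k$ in $Q$ and a homomorphism $\psi\colon Q_0\to\GamL(n_0,\F)$ with kernel $C_{Q_0}(T_1)$. Let $Q_1$ be the normal core of $Q_0$. Choose $c_i\in Q$ with $T_i^{c_i}=T_1$, and set $\psi_i(x)=\psi(x^{c_i})$ for $x\in Q_1$. Each $\psi_i$ has image $\psi(Q_1)$, and the kernels $C_{Q_1}(T_i)$ intersect trivially. Repeating homomorphisms and enlarging the dimension, we may use one integer $n$ for all three bounds.
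\end{proof}

The next lemma is the elementary part of Shintani descent.

\begin{lemma}\label{L:Norm}
If $g\in\GamL(n,\F)$ maps to an element of order $f$ in $\Aut(\F)$, then $g$ has order at most $\abs{\F}^{n/f}\log\abs{\F}$.
\end{lemma}

\begin{proof}
Write $g=x\sigma$ with $x\in\GL(n,\F)$ and $\sigma\in\Aut(\F)$. The matrix $u=g^f$ commutes with $g$, so $\sigma(u)=x^{-1}ux$. The characteristic polynomial of $u$ therefore has coefficients in the fixed field $\F_0$ of $\sigma$. Hence the ring $\F_0[u]$ has at most $\abs{\F_0}^n=\abs{\F}^{n/f}$ elements, which bounds the order of $u$. Finally, $f\leq\log\abs{\F}$.
\end{proof}

\section{Infinite Groups}

The main technical result is Proposition \ref{P:Main}. Throughout, $\Gamma$ is finitely generated, and we identify quotients of $\Gamma$ that have the same kernel. Thus $\Gamma$ has finitely many quotients of each finite order.

\subsection{A criterion for bounded rank}

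\begin{lemma}\label{L:Cover}
If $G$ is finitely generated and $n\in\N$, there is a finite set $Y\subset G$ such that, among any $n$ subgroups whose union contains $Y$, one has index at most $n$.
\end{lemma}

\begin{proof}
Otherwise, for each $m$ the ball of radius $m$ is covered by subgroups $A_{m,1},\dots,A_{m,n}$ of index greater than $n$. Along a subsequence, their indicator functions converge pointwise to those of subgroups $A_1,\dots,A_n$ that cover $G$. By B.~H.~Neumann's lemma \cite{Neu54}, some $A_i$ has index at most $n$. This $A_i$ is finitely generated, so it lies in $A_{m,i}$ for large $m$ in the subsequence, a contradiction.
\end{proof}

\begin{proposition}\label{P:Rank}
Given $\Gamma$ and $\delta>0$, there are a finite index normal subgroup $\Gamma_*$ and a finite non-empty set $\cY$ of cosets of $[\Gamma_*,\Gamma_*]$ in $\Gamma$ with the following property. Let $B\in\N$, and let $Q$ be a finite malabelian quotient of $\Gamma$ such that
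\begin{itemize}
\item[(a)] $m_1(Q)\geq\abs{Q}^\delta$, and
\item[(b)] each coset in $\cY$ contains an element whose order in $Q$ is at most $B$ or at least $\abs{Q}^\delta$.
\end{itemize}
Then $Q$ embeds in $\GL(r,\F)$ for some finite field $\F$, where $r=r(\delta,B)$ depends only on $\delta$ and $B$.
\end{proposition}

\begin{proof}
Take $n=n(\delta)$ from Lemma \ref{L:Semilinear}. Let $\Gamma_*$ be the intersection of the finitely many normal subgroups $G\lhd\Gamma$ of index at most $n$. For each such $G$, let $Y_G\subset G$ be the set given by Lemma \ref{L:Cover}, enlarged to contain $1$. Let $\cY$ consist of the cosets of $[\Gamma_*,\Gamma_*]$ that meet some $Y_G$.

Now let $Q$ be as in the statement. Groups of bounded order can be embedded by the regular representation, so we may assume $\log\abs{Q}\leq\abs{Q}^{\delta/2n}$. Take $Q_1$, $\F$ and $\psi_i$ from Lemma \ref{L:Semilinear}, and let $G$ be the preimage of $Q_1$ in $\Gamma$. Let $\sigma_i\colon G\to\Aut(\F)$ be the homomorphism induced by $\psi_i$. The $\sigma_i$ have a common image, which is cyclic of some order $e$, and they all kill $[\Gamma_*,\Gamma_*]$.

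Suppose $y\in G$ has order at least $\abs{Q}^\delta$ in $Q$. Then some $\psi_i(y)$ has order at least $\abs{Q}^{\delta/n}$. If $\sigma_i(y)$ has order $f$, Lemma \ref{L:Norm} gives
\[ \abs{Q}^{\delta/n}\leq\abs{Q}^{n/f}\log\abs{Q}, \]
so $f\leq2n^2/\delta$. If instead $y$ has order at most $B$ in $Q$, then so does every $\sigma_i(y)$. Set $E=\lceil\max\{B,2n^2/\delta\}\rceil!$. By (b), the $n$ subgroups $\set{x\in G:\sigma_i(x)^E=1}$ cover $Y_G$. One of them therefore has index at most $n$ in $G$, and so $e\leq nE$.

The image of $\bigcap_i\ker\sigma_i$ has index at most $n(nE)^n$ in $Q$. On this subgroup, $\psi_1\oplus\dots\oplus\psi_n$ is a faithful linear representation of dimension $n^2$. Inducing it to $Q$ completes the proof.
\end{proof}

\subsection{Linear groups}

\begin{lemma}\label{L:Noether}
For any family of representations $\rho_j\colon\Gamma\to\GL(n,\mathbf{L}_j)$ over fields, with $n$ fixed, there are finitely many fields $\K_i$ and a homomorphism $\Gamma\to\prod_i\GL(n,\K_i)$ with kernel $\bigcap_j\ker\rho_j$.
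\end{lemma}

\begin{proof}
The product of the $\rho_j$ takes values in $\GL(n,\mathcal{O})$ for a finitely generated subring $\mathcal{O}\subset\prod_j\mathbf{L}_j$. This ring is reduced and Noetherian. It therefore embeds in the product of the fraction fields of the domains $\mathcal{O}/\mathfrak{p}$, where $\mathfrak{p}$ runs over its finitely many minimal primes.
\end{proof}

\begin{lemma}\label{L:Cosets}
Let $N\lhd\Gamma$, and suppose that $\rho(N)$ is not virtually solvable for some representation $\rho\colon\Gamma\to\GL(n,\K)$ over a field. Then $N$ survives in an infinite malabelian quotient $\Lambda$ of $\Gamma$ in which every coset of every non-trivial normal subgroup contains an element of infinite order.
\end{lemma}

\begin{proof}
We may take $\K$ algebraically closed. Let $\bG_0$ be the Zariski closure of $\rho(\Gamma)$ modulo its connected solvable radical. The closure of the image of $N$ is an infinite normal subgroup, so it contains a simple factor of $\bG_0^\circ$. Let $\mathbf{H}$ be the product of the $\bG_0$--conjugates of this factor, let $\bG=\bG_0/C_{\bG_0}(\mathbf{H})$, and let $\Lambda$ be the image of $\Gamma$ in $\bG$. Then $\Lambda$ is dense in $\bG$ and $N$ survives in $\Lambda$. The group $\bG^\circ$ is the image of $\mathbf{H}$. It is semisimple, it has trivial centralizer in $\bG$, and its simple factors are permuted transitively by $\bG$.

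If $1\neq A\lhd\Lambda$, then $[\overline{A},\bG^\circ]$ is a non-trivial closed connected normal subgroup of $\bG$. Hence $\overline{A}\supset\bG^\circ$. It follows that $\Lambda$ is infinite and malabelian.

Suppose a coset $yA$ consists of torsion elements. The torsion elements of a finitely generated linear group have bounded order \cite[Ch 4]{Weh73}. So an identity $x^e=1$ holds on $yA$, and hence on $y\bG^\circ$. By the conjugacy theorems, some $g\in y\bG^\circ$ normalizes a Borel subgroup of $\bG^\circ$ and a maximal torus in it. Then $g$ permutes the positive coroots, so it centralizes the one-dimensional torus defined by their sum. Every $t$ in this torus satisfies $1=(gt)^e=g^et^e=t^e$, which is absurd.
\end{proof}

\subsection{Common multiples in malabelian quotients}

In the rest of this section we assume $\RF_\Gamma(m)\leq Cm^D$ for all $m\geq 1$, where $C,D\geq1$. In particular, $\Gamma$ is residually finite. The next proposition replaces the estimate for least common multiples used in \cite{BM16}.

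\begin{proposition}\label{P:CM}
There exists $\ell_0$ such that the following holds for all integers $\ell\geq\ell_0$. Let $S\subset\Gamma$ be a non-empty set of at most $\ell$ elements, each of norm at most $\ell$. Suppose that either
\begin{itemize}
\item[(a)] there is a malabelian quotient of $\Gamma$, finite or infinite, in which every element of $S$ survives, or
\item[(b)] $S=\set{s}$ and $\ncl{s}$ is not solvable.
\end{itemize}
Then $\Gamma$ has a malabelian quotient of order at most $\ell^{4D}$ in which every element of $S$ survives.
\end{proposition}

\begin{proof}
Set $h=\lceil\log\ell\rceil$ and $d=\lfloor\frac14\log\ell\rfloor$. Label the leaves of a complete binary tree of height $h$ by elements of $S$, using every element. Join $2^d$ copies of this labelled tree to form a complete binary tree of height $h+d$, with root $o$.

For each vertex $v$ we define a normal subgroup $W_v$ and, for each integer $L\geq0$, a finite subset $Y_v(L)\subset W_v$. At a leaf labelled $s$, set $W_v=\ncl{s}$ and $Y_v(L)=\set{s}$. At a vertex $v$ with children $u,u'$, set
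\[ W_v=[W_u,W_{u'}],\qquad Y_v(L)=\set{[y^\mu,y'] : y\in Y_u(L),\ y'\in Y_{u'}(L),\ \norm{\mu}\leq L}. \]
All vertices at height $h$ carry the same subgroup $W$. We have $W\subset\bigcap_{s\in S}\ncl{s}$ and $W_o=W^{(d)}$. Either hypothesis implies $W_o\neq1$. By induction on $j$, the elements of $Y_v(L)$ at height $j$ have norm at most $4^j(\ell+2L)-2L$. So the elements of $Y_o(L)$ have norm at most $4\ell^{5/2}(\ell+2L)$.

\emph{Claim.} If $Q$ is a finite quotient of $\Gamma$ and $L\geq\log\abs{Q}$, then the image of $Y_v(L)$ normally generates the image of $W_v$.

This is clear at the leaves. Suppose it holds at the children $u,u'$ of $v$, and work in $Q$ modulo the normal closure of $Y_v(L)$. By Lemma \ref{L:Basic}(a), the elements $y^\mu$ with $y\in Y_u(L)$ and $\norm{\mu}\leq L$ generate the image of $W_u$. Hence $Y_{u'}(L)$ centralizes this image. The centralizer is normal, so it contains the image of $W_{u'}$. This proves the claim.

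Since $W_o$ survives in some finite quotient, the claim shows that $Y_o(L)\neq\set{1}$ for large $L$. Let $L$ be \emph{minimal} with this property, and choose $1\neq\eta\in Y_o(L)$. Then $\eta$ survives in a finite quotient $Q$ with
\begin{equation}\label{E:Size}
\abs{Q}\leq C\big(4\ell^{5/2}(\ell+2L)\big)^D.
\end{equation}
As $W_o$ survives in $Q$, the claim and the minimality of $L$ give $L\leq\lceil\log\abs{Q}\rceil$. If $L>\ell$, this and \eqref{E:Size} yield $L\leq1+\log\big(C(12L^{7/2})^D\big)$, which is false when $\ell_0$ is large. Thus $L\leq\ell$, and for $\ell_0$ large we obtain
\[ \abs{Q}\leq C(12\ell^{7/2})^D\leq\ell^{4D},\qquad d\geq c_0\log\log(4\abs{Q}). \]
Since $W^{(d)}$ survives in $Q$, Lemma \ref{L:Basic}(b) shows that $W$ survives in a malabelian quotient of $Q$. Every $s\in S$ survives there, because $W\subset\ncl{s}$.
\end{proof}

\begin{lemma}\label{L:Radical}
Let $N\lhd\Gamma$.
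\begin{itemize}
\item[(a)] If $N$ is virtually solvable, it survives in only finitely many finite malabelian quotients of $\Gamma$.
\item[(b)] If $N=\ncl{\gamma}$ is not virtually solvable, it survives in infinitely many.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds for any finitely generated group. The subgroup $N$ has a characteristic solvable subgroup $N_0$ of finite index, and $N_0$ dies in every malabelian quotient. If $N$ survives in a finite malabelian quotient $Q$, its image contains the socle. The socle then has order at most $[N:N_0]$, which bounds $\abs{Q}$.

For (b), suppose there are only finitely many such quotients. Let $\Gamma_0$ be the intersection of their kernels, or $\Gamma$ if there are none. Then $N_1=N\cap\Gamma_0$ has finite index in $N$ and dies in every finite malabelian quotient. By Proposition \ref{P:CM}(b), every element of $N_1$ has solvable normal closure. The subgroup $[N,\Gamma_0]\subset N_1$ is normally generated by the elements $[\gamma,z]$, with $z$ in a finite generating set of $\Gamma_0$. So it is solvable. It contains $[N_1,N_1]$, so $N$ is virtually solvable, a contradiction.
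\end{proof}

\begin{proposition}\label{P:Main}
There exists $n\in\N$, depending only on $D$, such that the following hold for every $\gamma\in\Gamma-R(\Gamma)$.
\begin{itemize}
\item[(a)] There is a linear representation $\rho$ of $\Gamma$ over a field such that $\rho(\ncl{\gamma})$ is not virtually solvable.
\item[(b)] The element $\gamma$ survives in infinitely many finite malabelian quotients that embed in $\GL(n,\F)$ for some finite field $\F$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\delta\leq1/(8D)$, depending only on $D$, so that Lemma \ref{L:Diam} holds with $\epsilon=1/(8D)$. Take $\Gamma_*$ and $\cY$ from Proposition \ref{P:Rank}. Let $\cQ$ be the set of finite malabelian quotients in which $\gamma$ survives. It is infinite by Lemma \ref{L:Radical}(b).

Call a finite set $Y\subset\Gamma$ \textbf{unbounded} if, for every $M$, there is a malabelian quotient, finite or infinite, in which $\gamma$ survives and all elements of $Y$ have order greater than $M$. For such a set and for $M$ large, we can apply Proposition \ref{P:CM}(a) with
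\[ S=\set{\gamma}\cup\set{y^j:y\in Y,\ 1\leq j\leq M},\qquad \ell=M^2. \]
This gives $Q_M\in\cQ$ with $\abs{Q_M}\leq M^{8D}$ such that
\begin{equation}\label{E:Order}
\text{every $y\in Y$ has order greater than $M\geq\abs{Q_M}^\delta$ in $Q_M$.}
\end{equation}
If $Y$ is non-empty, then $\abs{Q_M}\to\infty$ and $m_1(Q_M)\geq\abs{Q_M}^\delta$.

\medskip
Part (a). We first find $B$, which may depend on $\gamma$, such that infinitely many members of $\cQ$ satisfy the hypotheses of Proposition \ref{P:Rank}. Fix a set $Y_0$ of representatives for $\cY$, and let $Y\subset Y_0$ be a maximal unbounded subset, possibly empty. By maximality there exists $B$ with the following property: if all elements of $Y$ have order greater than $B$ in some $Q\in\cQ$, then all elements of $Y_0-Y$ have order at most $B$ in $Q$.

If $Y$ is non-empty, the quotients $Q_M$ of \eqref{E:Order} with $M\geq B$ are as required.

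If $Y$ is empty, then hypothesis (b) of Proposition \ref{P:Rank} holds for all of $\cQ$. We need arbitrarily large $Q\in\cQ$ with $m_1(Q)\geq\abs{Q}^\delta$. Let $M$ be large. By \cite{Zel}, finite groups with a given number of generators and a given exponent have bounded order. Hence some $g\in\Gamma$ has order greater than $M$ in some member of $\cQ$. Choose such a $g$ with $L=\norm{g}$ minimal. Apply Proposition \ref{P:CM}(a) with $S=\set{\gamma,g,g^2,\dots,g^M}$ and $\ell=\max\{L,M\}^2$. We obtain $Q\in\cQ$ in which $g$ has order greater than $M$, with
\[ M<\abs{Q}\leq\max\{L,M\}^{8D}. \]
If $L\leq M$, then $m_1(Q)>M\geq\abs{Q}^\delta$. If $L>M$, the minimality of $L$ shows that $Q$ has diameter at least $L\geq\abs{Q}^{1/(8D)}$ with respect to the image of $X$. Then $m_1(Q)\geq\abs{Q}^\delta$ by Lemma \ref{L:Diam}.

In both cases, infinitely many members of $\cQ$ are linear of dimension $r(\delta,B)$. By Lemma \ref{L:Noether}, they are all quotients of the image of a single product $\rho_1\times\dots\times\rho_s$ of representations over fields. By Lemma \ref{L:Radical}(a), applied to that image, the image of $\ncl{\gamma}$ is not virtually solvable. Hence some $\rho_i(\ncl{\gamma})$ is not virtually solvable.

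\medskip
Part (b). By (a), $\gamma$ survives in a quotient $\Lambda$ as in Lemma \ref{L:Cosets}. Since $\Lambda$ is infinite and malabelian, $[\Gamma_*,\Gamma_*]$ survives in $\Lambda$. We can therefore choose a new set $Y$ of representatives for $\cY$, all of infinite order in $\Lambda$. This set is non-empty and unbounded. By \eqref{E:Order}, the resulting quotients $Q_M$ satisfy the hypotheses of Proposition \ref{P:Rank} with $B=1$. So we may take $n=r(\delta,1)$.
\end{proof}

\section{Proofs of Theorems \ref{T:Main} and \ref{T:Structure}}

\begin{proof}[Proof of Theorem \ref{T:Structure}]
Take $n$ from Proposition \ref{P:Main}. Each $\gamma\notin R(\Gamma)$ survives in a sequence of distinct finite malabelian quotients $Q_j\leq\GL(n,\F_{q_j})$. A non-principal ultraproduct of these gives a representation $\rho_\gamma\colon\Gamma\to\GL(n,\K_\gamma)$ over a field, with $\rho_\gamma(\gamma)\neq1$. By Lemma \ref{L:Radical}(a), each element of $R(\Gamma)$ dies in all but finitely many $Q_j$, so $\rho_\gamma$ kills $R(\Gamma)$. Thus $\bigcap_\gamma\ker\rho_\gamma=R(\Gamma)$, and Lemma \ref{L:Noether} gives the embedding.

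If $\Gamma=R(\Gamma)$, then $\Gamma$ is a product of finitely many virtually solvable normal subgroups, and so is virtually solvable. Otherwise, Proposition \ref{P:Main}(a) gives a linear quotient that is not virtually solvable. This quotient contains a non-abelian free subgroup by Tits \cite{Tit72}, and hence so does $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
The implications (d)$\Rightarrow$(c)$\Rightarrow$(b)$\Rightarrow$(a) hold for all finitely generated groups. A finitely generated linear group over a field satisfies (c), by \cite{BM15} and \cite[Prop 3.8(a)]{BM16}. Applying this to each factor gives the first implication. For the second, the map $g\mapsto\mathrm{diag}(g,\det g^{-1},1)$ embeds $\GL(n,\F_q)$ in the simple group $\PSL(n+2,\F_q)$. When $\GL(n,\F_q)$ is non-trivial it has order at least $q^{n^2/4}$, so $\abs{\PSL(n+2,\F_q)}\leq\abs{\GL(n,\F_q)}^{36}$. The third implication is immediate. When $R(\Gamma)=1$, Theorem \ref{T:Structure} gives (a)$\Rightarrow$(d).

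It remains to show that (a) implies linearity over a single field for the three listed classes. Virtually cyclic groups are linear, and all other hyperbolic groups are acylindrically hyperbolic. So we may assume $\Gamma$ is infinite and either malabelian or acylindrically hyperbolic. In both cases
\begin{equation}\label{E:Prime}
\text{$R(\Gamma)$ is finite, and any two infinite normal subgroups intersect non-trivially.}
\end{equation}
For malabelian groups this follows from the definition, since a finite normal subgroup has a centralizer of finite index. An acylindrically hyperbolic group has finite amenable radical and is not a direct product of two infinite groups, and its infinite normal subgroups are again acylindrically hyperbolic \cite[Cor 1.5 and \S7]{Osi16}. These facts give \eqref{E:Prime} in the second case.

By (a), $\Gamma$ is residually finite, so it has a finite index normal subgroup $\Gamma_0$ with $\Gamma_0\cap R(\Gamma)=1$. Theorem \ref{T:Structure} provides representations $\rho_1,\dots,\rho_s$ over fields such that the subgroups $\Gamma_0\cap\ker\rho_i$ intersect trivially. Every non-trivial normal subgroup of $\Gamma$ contained in $\Gamma_0$ is infinite. By \eqref{E:Prime} and induction, some $\Gamma_0\cap\ker\rho_i$ is trivial. Inducing $\rho_i|_{\Gamma_0}$ gives a faithful representation of $\Gamma$.
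\end{proof}

\section{Proof of Theorem \ref{T:Examples}}

We construct a linear group $\Lambda$ with a very sparse sequence of relations. We then add coordinates in which these relations fail one at a time. Each relation is so long that its failure is cheap to detect. The permutations we use are those of B.~H.~Neumann \cite{Neu37}, which were applied to residual finiteness growth in \cite{BS16,Bra24}. The use of fibre products to build exotic subgroups of right-angled Artin groups goes back to Mihailova \cite{Mih58}; see also Bridson \cite{Bri13}.

\subsection{A linear group with sparse relations}

Set $k_1=5$. Recursively, let $n_i$ be the least integer with
\[ n_i\geq2^{k_i^3},\qquad n_i\equiv1\pmod{k_i},\qquad n_i\equiv0\pmod{k_j}\ \text{ for } j<i, \]
and let $k_{i+1}$ be the least prime greater than $n_i+2$. Let $A$ be the free group on $a,b$. Set $r_i=[a,a^{b^{n_i}}]$, and let $N$ be the normal closure of all the $r_i$. Define surjections
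\[ \theta_j\colon A\to\Alt(k_j),\qquad \theta_j(a)=(1\,2\,3),\quad \theta_j(b)=(1\,2\,\cdots\,k_j). \]
The $3$--cycle $\theta_j(a^{b^{n_i}})$ equals $(1\,2\,3)$ if $i>j$, is disjoint from $(1\,2\,3)$ if $i<j$, and equals $(2\,3\,4)$ if $i=j$. Hence
\begin{equation}\label{E:Theta}
\theta_j(r_i)=1\text{ for }i\neq j,\text{ and $\theta_j(r_j)$ is a double transposition of }\set{1,2,3,4}.
\end{equation}

\begin{lemma}\label{L:Short}
If $w\in N$ has length less than $n_j$, then $\theta_j(w)=1$.
\end{lemma}

\begin{proof}
The normal closure of $a$ is free on the elements $a_u=a^{b^u}$ with $u\in\Z$. Within it, $N$ is the normal closure of the commutators $[a_u,a_{u+n_i}]$. The element $w$ is a word in the $a_u$ with $u$ in an interval $I$ of diameter less than $n_j$. Write $w$ as a product of conjugates of these commutators and their inverses, and apply the retraction that kills $a_u$ for $u\notin I$. This shows that $w$ lies in the normal closure of $r_1,\dots,r_{j-1}$. Now use \eqref{E:Theta}.
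\end{proof}

The group $A/N$ is recursively presented. By Higman's theorem \cite{Hig61}, it embeds in a finitely presented group $H$. Choose a finite generating set of $H$ that includes the images of $a$ and $b$. We obtain a finitely generated free group $\Phi$ having $A$ as a free factor, and a surjection $\pi\colon\Phi\to H$ with $A\cap\ker\pi=N$. The fibre product
\[ P=\set{(u,v)\in\Phi\times\Phi:\pi(u)=\pi(v)} \]
is finitely generated, by the elements $(x,x)$ and $(r,1)$ for the generators $x$ and relators $r$ of $H$. Set
\[ E=P\cap(A\times1)=N\times1,\qquad \Lambda=\langle P,t\mid[t,e]=1\text{ for }e\in E\rangle. \]
By Britton's lemma, $\Lambda$ embeds in $\langle\Phi\times\Phi,t\mid[t,(a,1)]=[t,(b,1)]=1\rangle$. This is a right-angled Artin group, so $\Lambda$ is torsion-free and linear \cite{DJ00}.

Moreover, $\Lambda$ has no non-trivial abelian normal subgroup. Indeed, $P$ has none, since it surjects onto both factors $\Phi$. The kernel of the retraction $\Lambda\to P$ that kills $t$ has none either: it acts freely on the Bass--Serre tree, so it is free, and it contains the non-commuting elements $t$ and $t^p$ for $p\in P-E$.

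\subsection{The examples}

Let $\kappa\colon P\to A$ be the first projection followed by a retraction $\Phi\to A$. Thus $\kappa(w,1)=w$ for $w\in N$. Fix a finite symmetric generating set of $P$, and let $c$ bound the lengths of the images of these generators under $\kappa$. We extend $\theta_j\circ\kappa$ to a homomorphism $\Theta_j\colon P*\langle t\rangle\to G_j$ in one of two ways:
\begin{itemize}
\item[(i)] $G_j=\Alt(k_j)$ and $\Theta_j(t)=(1\,2\,3)$.
\item[(ii)] $G_j=\Z^{k_j}\rtimes\Alt(k_j)$ and $\Theta_j(t)$ is the first standard basis vector.
\end{itemize}
Let $\Gamma$ be the image of $P*\langle t\rangle$ in $\Lambda\times\prod_jG_j$. The two choices define $\Gamma_1$ and $\Gamma_2$.

\begin{lemma}\label{L:Britton}
Let $w$ be a word of length $m$ in $t^{\pm1}$ and the generators of $P$. If $w$ is trivial in $\Lambda$ and $cm<n_j$, then $\Theta_j(w)=1$.
\end{lemma}

\begin{proof}
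By Britton's lemma, $w$ can be reduced to a word that has no letter $t^{\pm1}$ and is trivial in $P$. Each step replaces a subword $t^{\pm1}ut^{\mp1}$ by $u$, where $u$ is a word in the generators of $P$ that represents an element of $E$. Such a $u$ has length at most $m$, so $\kappa(u)\in N$ has length less than $n_j$. By Lemma \ref{L:Short}, $\Theta_j(u)=1$. Hence no step changes the image under $\Theta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Examples}]
We first bound $\RF_{\Gamma,\mathrm{L}}$. Let $w$ be a word of length $m$ that is non-trivial in $\Gamma$. If it is non-trivial in the linear group $\Lambda$, we use the polynomial bound on $\RF_{\Lambda,\mathrm{L}}$. Otherwise $\Theta_j(w)\neq1$ for some $j$, and Lemma \ref{L:Britton} gives $k_j^3\leq\log n_j\leq\log(cm)$. In both constructions, the affine action on $\Z^{k_j}$ embeds $G_j$ in $\GL(k_j+1,\Z)$, and the entries of $\Theta_j(w)$ have absolute value at most $m$. So $\Theta_j(w)$ remains non-trivial modulo some prime $p=O(\log 2m)$, and
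\[ \abs{\GL(k_j+1,\F_p)}\leq p^{(k_j+1)^2}=O(m). \]
Thus $\Gamma$ satisfies (c) of Theorem \ref{T:Main}, and hence also (b) and (a).

Next, let $\hat r_j=(r_j,1)\in E$. By \eqref{E:Theta}, the commutator $[t,\hat r_j]$ is non-trivial in $G_j$. It is trivial in $\Lambda$ and in $G_i$ for $i\neq j$. Its normal closure $Z_j$ in $\Gamma$ is therefore supported in the coordinate $G_j$. In case (i), $Z_j=\Alt(k_j)$. In case (ii), $Z_j$ contains the difference of two basis vectors that are exchanged by $\theta_j(r_j)$. In both cases,
\begin{equation}\label{E:Cent}
\hat r_j\text{ centralizes $Z_i$ if and only if }i\neq j.
\end{equation}
So the centralizers of the sets $Z_1\cup\dots\cup Z_j$ form an infinite strictly descending chain. This is impossible in a finitely generated subgroup of $\GL(n,\mathcal{O})$ with $\mathcal{O}$ commutative. Indeed, we may take $\mathcal{O}$ finitely generated, hence Noetherian. The $\mathcal{O}$--spans of these sets in the matrix ring then stabilize, and so do their centralizers.

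Finally, let $Z$ be the kernel of $\Gamma\to\Lambda$. By Lemma \ref{L:Britton}, $Z\subset\bigoplus_jG_j$.

In case (i), $Z=\bigoplus_j\Alt(k_j)$. Since $R(\Lambda)=1$, every virtually solvable normal subgroup $V$ of $\Gamma_1$ lies in $Z$, and so is a product of finitely many $Z_j$. In particular, $V$ is abelian only if it is trivial. The remaining $Z_j$ embed in $\Gamma_1/V$ and still satisfy \eqref{E:Cent}. Hence $\Gamma_1/V$ is not linear over any commutative ring.

In case (ii), $Z$ lies in the normal closure of $t$, so $Z\subset\bigoplus_j\Z^{k_j}$. Both $Z$ and $\Lambda$ are torsion-free, and therefore so is $\Gamma_2$.
\end{proof}

\end{document}
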